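# Categoricity in two successive cardinals: the exact scope of Shelah's existence theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shelah proved that a PC$_\lambda$ abstract elementary class categorical in $\lambda$ and $\lambda^+$ has a model of size $\lambda^{++}$ when $\lambda$ is $\aleph_0$ or a strong limit of countable cofinality. We show that this implication holds at $\lambda$ if and only if well-ordering is not definable at $\lambda$. Without the PC$_\lambda$ hypothesis it fails at every infinite $\lambda$. This answers questions of Shelah and Grossberg. We also strengthen Shelah's conclusion for $L_{\omega_1,\omega}(Q)$, answering another of his questions: an $\aleph_1$-categorical sentence has a model of size $\aleph_2$ in which every uncountable definable set has size $\aleph_2$. All proofs are in ZFC.

## 1. Introduction

"AEC" means abstract elementary class, and "categorical in $\lambda$" means having exactly one model of size $\lambda$ up to isomorphism. We write $K_\lambda$ for the class of members of $K$ of size $\lambda$.

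A class is PC$_\lambda$ if it consists of the reducts of the models of a sentence of $L_{\lambda^+,\omega}$. An AEC $(K,\le)$ is PC$_\lambda$ if both $K$ and the class of pairs $(N,M)$ with $M\le N$ are PC$_\lambda$. This is equivalent to the omitting-types definition in [Sh88r, 1.4]. We use freely that the chain axioms of an AEC extend to directed unions [Sh88r, 1.6].

### Previous results

We start from Shelah's existence theorem [Sh88r, 3.11 and 3.18].

**(S1)** Let $\lambda$ be $\aleph_0$ or a strong limit of cofinality $\omega$. A PC$_\lambda$ AEC with $\mathrm{LS}(K)\le\lambda$ that is categorical in $\lambda$ and $\lambda^+$ has a model of size $\lambda^{++}$.

**(S2)** An $\aleph_1$-categorical sentence of $L_{\omega_1,\omega}(Q)$ has a model of size $\aleph_2$. Here $Q$ means "there are uncountably many".

Shelah also treats certain PC$_\mu$ classes with $\mu<\lambda$. Three questions were left open.

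1. Does (S1) hold for every $\lambda$? This is [Sh88r, Task 0.1(4) and Problem 3.21].
2. Does it hold without the PC$_\lambda$ hypothesis? This is Grossberg's question [Sh576, Problem (5), p. 34]. See also [Va, Question 1.2] and [MVY, Problem 1.1].
3. In (S2), can every uncountable definable set be made to have size $\aleph_2$? This is [Sh88r, Question 3.19].

The known results toward the first two questions are positive and need further hypotheses.

- If $2^\lambda<2^{\lambda^+}<2^{\lambda^{++}}$, categoricity in the three cardinals $\lambda,\lambda^+,\lambda^{++}$ gives a model of size $\lambda^{+++}$ (Shelah [Sh576], in the form quoted in [Va, Fact 1.3]).
- Categoricity throughout $[\mathrm{LS}(K),\mu]$, for a limit cardinal $\mu>\mathrm{LS}(K)$, gives a model of size $\mu^+$ (Vasey [Va]).
- Amalgamation, no maximal models, stability and continuity of splitting, all in $\lambda$, give a model of size $\lambda^{++}$ (Mazari-Armida, Vasey and Yang [MVY], improving [MY]).

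On the negative side, the well-orders of type at most $\lambda^+$ under end extension form an AEC that is categorical in $\lambda^+$ and has no larger model [Sh88r, 3.2]. But this class has $\lambda^+$ models of size $\lambda$.

### New results

We answer all three questions. Say that *well-ordering is definable at $\lambda$* if the class of well-orders of size $\lambda$ is PC$_\lambda$.

**Theorem A.** For every infinite $\lambda$ there is an AEC $K$ with $\mathrm{LS}(K)=\lambda$ that has exactly two models up to isomorphism, one of size $\lambda$ and one of size $\lambda^+$. It has amalgamation and joint embedding. Moreover:

(a) If well-ordering is definable at $\lambda$, in particular if $\operatorname{cf}\lambda>\omega$, then $K$ is PC$_\lambda$.

(b) If $\lambda=\aleph_0$, the countable models form a Borel class and the strong submodel relation on them is coanalytic.

For AECs with countable Löwenheim–Skolem number, PC$_{\aleph_0}$ amounts to analyticity of the countable models and their ordering [BL]. So by (b), "analytic" cannot be replaced by "coanalytic" in Shelah's theorem. Theorem A also shows that the three cardinals in [Sh576] cannot be reduced to two, whatever the cardinal arithmetic.

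**Theorem B.** For an infinite cardinal $\lambda$, the following are equivalent.

(i) Every PC$_\lambda$ AEC with $\mathrm{LS}(K)\le\lambda$ that is categorical in $\lambda$ and $\lambda^+$ has a model of size $\lambda^{++}$.

(ii) Well-ordering is not definable at $\lambda$.

For strong limit $\lambda$, and under GCH for all $\lambda$, these conditions hold exactly when $\operatorname{cf}\lambda=\omega$.

The implication (ii)⇒(i) is Shelah's argument (compare [Sh88r, 3.12]). The converse is new.

**Theorem C.** Suppose $\psi\in L_{\omega_1,\omega}(Q)$ has exactly one model $M$ of size $\aleph_1$ up to isomorphism. Then $M$ has an $L_{\omega_1,\omega}(Q)$-elementary extension $N$ of size $\aleph_2$ in which every subset definable in $L_{\omega_1,\omega}(Q)$ from finitely many parameters is countable or has size $\aleph_2$. In particular, $N$ also satisfies $\psi$ when $Q$ is read as "there are at least $\aleph_2$".

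### Methods and credit

For Theorem A we disguise Shelah's well-order example. A single model of size $\lambda$ carries no trace of the order, but a pair $M\subseteq N$ determines the order on the new points.

The disguise uses torsors and a parity relation, a device of Hart and Shelah [HS]. A closely related use appears in [OAI], for a different problem. There a countable matrix of bits is absorbed by a change of origins, and strong extensions are restricted by invariants of the new columns.

## 2. The construction

Fix an infinite cardinal $\lambda$. Sums of bits are taken in $\mathbb F_2$.

### Arrays

Let $D$ be the set of finite subsets of $\lambda$. For $\xi<\lambda$ define $z_\xi:D\to\mathbb F_2$ by
$$z_\xi(d)=0\iff \xi\in d.$$
Let $V$ be the linear span of the $z_\xi$, so $|V|\le\lambda$. The sum $z_{\xi_1}+\dots+z_{\xi_n}$ vanishes at $\{\xi_1,\dots,\xi_n\}$. Hence
$$\text{the only constant function in }V\text{ is }0.\tag{1}$$

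For a set $X$, let $U(X)$ be the group of finite subsets of $X^2$ under symmetric difference. We identify such subsets with their characteristic functions.

Given $r:X^2\to\mathbb F_2$, define a structure $M(X,r)$. Its universe is the disjoint union of
$$X,\qquad S=D\times U(X),\qquad T=X^2\times V.$$
It has the following relations.

- Unary predicates for $X$, $S$, $T$, and for each $S_d=\{d\}\times U(X)$.
- The ternary relation "$t\in T_{(x,y)}$", where $T_c=\{c\}\times V$.
- The relation on $(x,y,s,s')$ saying that $s=(d,u)$ and $s'=(d,u+\{(x,y)\})$ for some $d,u$.
- For each $v\in V$, the graph of the map $(c,w)\mapsto(c,w+v)$ on $T$.
- The relation $e(s,t)=1$ on $S\times T$, where
$$e\big((d,u),(c,v)\big)=r(c)+u(c)+v(d).$$

The vocabulary is relational and has size $\lambda$. If $Y\subseteq X$, then $M(Y,r{\restriction}Y^2)$ is a substructure of $M(X,r)$.

Call a structure an *array* if it is isomorphic to some $M(X,r)$. In an array $N$, the relations give a free transitive action of $U(X^N)$ on each $S_d^N$, and of $V$ on each $T_c^N$. For $s\in S_d^N$ and $t\in T_c^N$ we have
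$$e(s+u,t+v)=e(s,t)+u(c)+v(d).\tag{2}$$

If $M\subseteq N$ are both arrays, the actions in $M$ are restrictions of those in $N$. Therefore
$$S_d^M=s+U(X^M)\ \text{ for any }s\in S_d^M,\qquad T^M=\bigcup_{c\in (X^M)^2}T_c^N.\tag{3}$$

**Lemma 1.** Let $N$ be an array and $\pi:X\to X^N$ a bijection. Suppose that $s_d\in S_d^N$ and $t_c\in T^N_{\pi c}$ satisfy
$$e(s_d,t_c)=r(c)\qquad(d\in D,\ c\in X^2).$$
Then
$$x\mapsto\pi x,\qquad (d,u)\mapsto s_d+\pi u,\qquad (c,v)\mapsto t_c+v$$
is an isomorphism $M(X,r)\to N$. Every isomorphism $M(X,r)\to N$ has this form.

*Proof.* The map is bijective because the actions are free and transitive. It preserves the fibres and the actions, and by (2) it preserves $e$. Conversely, an isomorphism respects the actions, so it has the stated form with $s_d$ and $t_c$ the images of $(d,0)$ and $(c,0)$. ∎

**Lemma 2.** All the structures $M(X,r)$ with $|X|=\lambda$ are isomorphic.

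*Proof.* It suffices to show $M(X,0)\cong M(X,r)$. Fix an injection $\xi:X^2\to\lambda$ and put
$$u_d(c)=r(c)\big(1+z_{\xi(c)}(d)\big).$$
This vanishes unless $\xi(c)\in d$, so $u_d\in U(X)$. In $M(X,r)$ take
$$s_d=(d,u_d),\qquad t_c=\big(c,\ r(c)z_{\xi(c)}\big).$$
Then $e(s_d,t_c)=0$ for all $d$ and $c$. Apply Lemma 1. ∎

Thus a single array of size $\lambda$ does not remember $r$. A pair of arrays does remember part of it.

Let $M\subseteq N$ be arrays and $c\in(X^N)^2$. Say that $c$ *has value $i$ over $M$* if there is $t\in T_c^N$ such that $e(s,t)=i$ for every $s\in S^M$. This notion is first-order definable in $(N,M)$ and has three properties.

**(V1)** There is at most one value. Indeed, suppose $t$ and $t+v$ witness values $i$ and $j$. Since $M$ meets every $S_d^N$, equation (2) shows that $v$ is constantly $i+j$. So $i=j$ by (1).

**(V2)** If $M\subseteq M'\subseteq N$ are arrays and $c$ has value $i$ over $M'$, then it has value $i$ over $M$.

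**(V3)** In $M(X,r)$, every $c\in X^2\setminus Y^2$ has value $r(c)$ over $M(Y,r{\restriction}Y^2)$. The witness is $(c,0)$.

### The class

From now on, for ordinals $x,y$, let $r(x,y)=1$ if and only if $x<y$. Put
$$M_\alpha=M(\alpha,r{\restriction}\alpha^2)\qquad(\lambda\le\alpha\le\lambda^+).$$
This is a continuous increasing chain.

Let $K$ be the class of structures isomorphic to some $M_\alpha$. Define $M\le N$ to mean that $M\subseteq N$ and
$$(N,M)\cong(M_\beta,M_\alpha)\quad\text{for some }\lambda\le\alpha\le\beta\le\lambda^+.$$

By Lemma 2, $K$ has exactly two isomorphism types, namely $M_\lambda$ and $M_{\lambda^+}$. Their sizes are $\lambda$ and $\lambda^+$. If $M\le N$ and $|M|=\lambda^+$, then $M=N$.

**Lemma 3.** Let $M\subseteq N$ be members of $K$ with $|M|=\lambda$. The following are equivalent.

(a) $M\le N$.

(b) There is a strict well-order $\prec$ of $X^N\setminus X^M$, of type at most $\lambda^+$, with the following property. Every $(x,y)\in(X^N)^2\setminus(X^M)^2$ has a value over $M$, and this value is $1$ exactly when $x\in X^M$ or $x\prec y$.

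(c) Every isomorphism $M_\alpha\to M$ extends to an isomorphism $M_\beta\to N$ for some $\beta\in[\alpha,\lambda^+]$.

*Proof.* (a)⇒(b) follows from (V3), and (c)⇒(a) is immediate.

Assume (b), and let $f:M_\alpha\to M$ be an isomorphism. Then $\alpha<\lambda^+$. By Lemma 1, $f$ is given by a bijection $\pi:\alpha\to X^M$ and elements $s_d,t_c\in M$.

Let $\beta=\alpha+\operatorname{otp}(\prec)$, so $\beta\le\lambda^+$. Extend $\pi$ by mapping $[\alpha,\beta)$ increasingly onto $(X^N\setminus X^M,\prec)$. For $c\in\beta^2\setminus\alpha^2$, the pair $\pi c$ has value $r(c)$ over $M$. Choose a witness $t_c$. Each $s_d$ lies in $M$, so $e(s_d,t_c)=r(c)$. Lemma 1 now gives an isomorphism $M_\beta\to N$ extending $f$. ∎

**Lemma 4.** If $M_\alpha\subseteq N\le M_\beta$, then $N=M_\gamma$ for some $\gamma\in[\alpha,\beta]$.

*Proof.* Let $x\in X^N$ and $y\in\beta\setminus X^N$. By (V3) and the definition of $N\le M_\beta$, the pair $(x,y)$ has value $1$ over $N$. By (V2) it has value $1$ over $M_\alpha$.

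Since $y\notin\alpha$, (V3) says that $(x,y)$ also has value $r(x,y)$ over $M_\alpha$. So $x<y$ by (V1).

Hence $X^N$ is an initial segment $\gamma$ of $\beta$, and $\gamma\ge\alpha$. Since $N$ contains every $(d,0)$, equation (3) gives $N=M_\gamma$. ∎

### Verification of the axioms

The class $K$ and the relation $\le$ are invariant under isomorphism. The relation is reflexive and refines the substructure relation.

*Transitivity.* Let $M\le N\le N'$. If $|N|=\lambda^+$, then $N=N'$. Otherwise, take an isomorphism $M_\beta\to N$ witnessing $M\le N$ and extend it by Lemma 3(c). The extension witnesses $M\le N'$.

*Coherence.* Let $M\subseteq N\le N'$ and $M\le N'$. We may assume $(N',M)=(M_\beta,M_\alpha)$. By Lemma 4, $N=M_\gamma$ with $\gamma\ge\alpha$, so $M\le N$.

*Unions.* Let $(N_i)_{i<\delta}$ be a continuous $\le$-increasing chain. If some $N_i$ has size $\lambda^+$, the chain is eventually constant. Otherwise, build an increasing sequence of isomorphisms $f_i:M_{\alpha_i}\to N_i$, using Lemma 3(c) at successors and unions at limits. Each $\alpha_i$ is below $\lambda^+$, so $\alpha=\sup_i\alpha_i\le\lambda^+$. Then $\bigcup_i f_i$ is an isomorphism from $M_\alpha$ onto $\bigcup_iN_i$. It shows that the union lies in $K$ and is a strong extension of every $N_i$.

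*Smoothness.* Suppose in addition that $N_i\le N$ for all $i$. We may assume $(N,N_0)=(M_\beta,M_\alpha)$. By Lemma 4, each $N_i$ is some $M_{\gamma_i}$. The union is therefore $M_{\sup_i\gamma_i}$, which is a strong submodel of $M_\beta$.

*Löwenheim–Skolem.* A subset of $M_\beta$ of size at most $\lambda$ lies in some $M_\alpha$ with $\alpha\le\beta$ and $\alpha<\lambda^+$. So $\mathrm{LS}(K)=\lambda$.

*Joint embedding and amalgamation.* Every model embeds strongly into $M_{\lambda^+}$. Let $M\le N_1,N_2$. The case $|M|=\lambda^+$ is trivial. Otherwise, fix an isomorphism $M_\lambda\to M$ and extend it to isomorphisms $g_l:M_{\beta_l}\to N_l$ for $l=1,2$. The maps $g_l^{-1}$ are strong embeddings into $M_{\lambda^+}$ that agree on $M$.

This proves Theorem A apart from (a) and (b).

## 3. Definability of the class

For $M\subseteq N$ in $K_\lambda$, the order in Lemma 3(b) can only be
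$$x\prec y\iff x,y\in X^N\setminus X^M\text{ and }(x,y)\text{ has value }1\text{ over }M.$$
If it is a well-order, its type is automatically below $\lambda^+$. So there is a first-order sentence $\varphi$ such that, for $M\subseteq N$ of size $\lambda$,
$$M\le N\iff M\cong N\cong M_\lambda,\quad (N,M)\models\varphi,\quad\text{and }\prec\text{ is well-founded}.\tag{4}$$

**Proof of A(b).** The isomorphism class of a countable structure is Borel, by Scott's theorem. Well-foundedness of a first-order definable relation is coanalytic. Apply (4). ∎

**Proof of A(a).** We first recall the classical fact that well-ordering is definable at $\lambda$ when $\operatorname{cf}\lambda>\omega$.

In that case every countable subset of $\lambda$ is bounded. So a linear order $\lhd$ on $\lambda$ is a well-order if and only if $(\eta,\lhd)$ embeds in $(\lambda,<)$ for each $\eta<\lambda$. This can be said in $L_{\lambda^+,\omega}$, using $\lambda$ constants that enumerate the universe and one function symbol for each $\eta$.

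Now suppose that well-ordering is definable at $\lambda$. The condition $M\cong N\cong M_\lambda$ is expressed by naming all elements with constants and giving the diagrams. Well-foundedness of the linear order $\prec$ is expressed by saying that it is contained in an auxiliary well-order of the universe. By (4), there is therefore a sentence $\chi\in L_{\lambda^+,\omega}$ whose reducts are exactly the pairs $(N,M)$ with $M\le N$ in $K_\lambda$. Replacing functions and constants by their graphs, we may take $\chi$ relational.

To cover all sizes, expand a pair $(N,M)$ by relations assigning a subset $N_{\bar a}$ to each finite tuple $\bar a$, including the empty tuple. Require the following.

- The entries of $\bar a$ lie in $N_{\bar a}$. If they lie in $M$, then $N_{\bar a}\subseteq M$.
- If every entry of $\bar a$ occurs in $\bar b$, then $N_{\bar a}\subseteq N_{\bar b}$ and $(N_{\bar b},N_{\bar a})$ satisfies $\chi$. Here the auxiliary symbols of $\chi$ are interpreted by new relations that take $\bar a,\bar b$ as extra arguments.

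These requirements form a sentence of $L_{\lambda^+,\omega}$.

If $M\le N$, such an expansion exists. Choose $N_{\bar a}$ depending only on the set of entries of $\bar a$, by induction on the size of that set, using the Löwenheim–Skolem and coherence axioms.

Conversely, given such an expansion, $N$ is the $\le$-directed union of all the $N_{\bar a}$. Also $M$ is the $\le$-directed union of those with $\bar a$ in $M$. Hence $M\le N$.

So the class of pairs is PC$_\lambda$. Adding the requirement $M=N$ shows that $K$ is PC$_\lambda$. ∎

## 4. Proof of Theorem B

Theorem A(a) gives (i)⇒(ii). Together with (S1), it also gives the last sentence of the theorem.

For (ii)⇒(i) we follow Shelah. Let $K$ satisfy the hypotheses of (i). Write its model $M$ of size $\lambda^+$ as the union of a strictly increasing continuous chain $(M_\alpha)_{\alpha<\lambda^+}$ of strong submodels of size $\lambda$.

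**Step 1: a decreasing sequence.** Consider the linear orders $I$ of size $\lambda$, with a least element, for which there are $N\in K_\lambda$ and a surjection $\rho:N\to I$ such that every set
$$N_i=\{x:\rho(x)\le i\}$$
is a strong submodel of $N$ of size $\lambda$.

This class of orders is PC$_\lambda$. To see this, put $N$ on the universe of $I$, let the witnesses for $N_i\le N$ take $i$ as an extra argument, and enforce the sizes by constants.

The class contains every ordinal $\gamma$ of size $\lambda$: take $N_i=M_{i+1}$ for $i<\gamma$, and let $N$ be their union. By (ii), it therefore contains an order with a descending sequence $i_0>i_1>\cdots$.

Let $J$ be the nonempty set of points below all the $i_n$. Put $C_n=N_{i_n}$ and
$$C=\bigcup_{j\in J}N_j=\bigcap_nC_n.$$
By coherence and smoothness, $C\in K_\lambda$ and $C\le C_n\le C_0$. Since $\rho$ is onto, $C\ne C_n$ for every $n$.

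**Step 2: placing a pair.** Let $A\le B$ be distinct members of $K_\lambda$. Then for club many $\delta$ there is a strong embedding $f:B\to M$ with $f[A]=M_\delta$.

Indeed, by categoricity in $\lambda$ we can build a continuous chain $(A_\alpha)_{\alpha<\lambda^+}$ with $(A_{\alpha+1},A_\alpha)\cong(B,A)$ for every $\alpha$. Its union is isomorphic to $M$. An isomorphism takes $A_\delta$ onto $M_\delta$ for club many $\delta$.

**Step 3: keeping a point outside.** Let $A\le B$ be in $K_\lambda$ and let $b\in B\setminus A$. Apply Step 2 to $(B,A)$ and to $(C_0,C)$ with the same $\delta$. After renaming, $A=M_\delta=C$ and $B,C_0\le M$.

Choose $n$ with $b\notin C_n$. Put $A'=C_n$ and $B'=M_\gamma$ for a large $\gamma$. Then
$$A\le A'\le B',\qquad A\ne A',\qquad B\le B',\qquad b\notin A'.$$

Iterate this $\lambda^+$ times, taking unions at limits. We obtain $A^*\le B^*$ in $K_{\lambda^+}$ with $b\in B^*\setminus A^*$. By categoricity, no model of size $\lambda^+$ is maximal. So there is a strictly increasing chain of length $\lambda^{++}$ in $K_{\lambda^+}$, and its union has size $\lambda^{++}$. ∎

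## 5. Proof of Theorem C

The argument of Section 4 can make one definable set grow. We need all uncountable definable sets to grow at once. The obstacle is that we do not know that tuples of the same type in $M$ are conjugate under automorphisms, and we do not assume amalgamation. Lemmas 5(b) and 8 overcome this.

Formulas have finitely many free variables. We use two standard facts.

**Fact 1** (Keisler [Ke70] and Shelah [Sh48]; see [Ba, §6.3] and the proof of [Sh88r, 3.18]). If a sentence of $L_{\omega_1,\omega}(Q)$ has at least one but fewer than $2^{\aleph_1}$ models of size $\aleph_1$, then one of these models realizes only countably many complete $L_{\omega_1,\omega}(Q)$-types of finite tuples.

**Fact 2** (Lopez-Escobar and Morley; see [Ke71, Theorem 12]). If a sentence of $L_{\omega_1,\omega}$ has a model in which a distinguished linear order has type $\omega_1$, then it has a countable model in which that order is not well-founded.

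### Setup

We may assume that the vocabulary is countable and relational. By Fact 1, $M$ realizes only countably many types. From now on, "type" means one of these. Each type is defined in $M$ by a single formula, namely a conjunction of formulas separating it from the other types.

Add a predicate for each type, and add the definitions of these predicates to $\psi$. Categoricity is preserved. In $M$, types now correspond bijectively to quantifier-free types.

Let $\mathcal K$ be the class of structures $A$ with the following two properties.

- Every finite tuple $\bar a$ of $A$ has the quantifier-free type of some tuple of $M$. We call the corresponding type the *label* of $\bar a$.
- If a type $q(\bar x,y)$ extends the label of $\bar a$, then the set
$$q(\bar a,A)=\{b\in A:\bar ab\text{ has label }q\}$$
is nonempty. We call such a pair $(q,\bar a)$ an *instance over $A$*.

The class $\mathcal K$ contains $M$, is axiomatizable in $L_{\omega_1,\omega}$, and is closed under unions of chains. By back-and-forth, any two countable members are isomorphic. The isomorphism can be chosen to match any two given tuples with the same label.

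Call $q(\bar x,y)$ *large* if $q(\bar m,M)$ is uncountable for the tuples $\bar m$ of type $q{\restriction}\bar x$. This does not depend on $\bar m$, since it is expressed by a formula. Otherwise call $q$ *small*. We use the same words for instances. For $A\subseteq B$ in $\mathcal K$, define:

- $A\le B$ if $q(\bar a,A)=q(\bar a,B)$ for every small instance over $A$;
- $A\ll B$ if $A\le B$ and $q(\bar a,A)\ne q(\bar a,B)$ for every large instance over $A$.

The relation $\le$ is a partial order satisfying the coherence, union and smoothness axioms. If $A\le B\ll C$, then $A\ll C$.

Call $A\in\mathcal K$ *correct* if its small instances define countable sets and its large instances define uncountable sets. In a correct structure, the label of each tuple is its actual $L_{\omega_1,\omega}(Q)$-type. This follows by induction on formulas. For the quantifiers, note that the set defined by $\theta(\bar a,y)$ is the union of the countably many sets $q(\bar a,A)$ with $\theta\in q$. Consequently,
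$$\text{every correct structure of size }\aleph_1\text{ is isomorphic to }M.\tag{5}$$

By closing off, write $M$ as the union of a continuous chain $(M_\alpha)_{\alpha<\omega_1}$ of countable members of $\mathcal K$, with $M_\alpha\le M$ and $M_\alpha\ll M_{\alpha+1}$. It follows that every countable member of $\mathcal K$ has a countable $\ll$-extension.

Conversely, take a $\le$-increasing $\omega_1$-chain of countable members of $\mathcal K$. If each large instance gains elements at uncountably many steps, then the union is correct and has size $\aleph_1$.

All structures compared by $\le$ below belong to $\mathcal K$.

**Lemma 5.** Let $A\le B$ be countable.

(a) For club many $\delta$ there is an embedding $f:B\to M$ with $f[B]\le M$ and $f[A]=M_\delta$.

(b) Suppose $\bar a$ in $A$ and $\bar m$ in $M$ have the same label. Then for stationarily many $\delta$ there is such an $f$ with $f(\bar a)=\bar m$.

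*Proof.* Fix $\bar a$ in $A$. Partition $\omega_1$ into stationary sets $S_{\bar c}$, indexed by the finite tuples $\bar c$ of countable ordinals. We build a continuous $\le$-chain $(N_\alpha)_{\alpha<\omega_1}$ of countable structures whose universes are subsets of $\omega_1$.

Given $N_\alpha$, choose an isomorphism $f_\alpha:A\to N_\alpha$. If $\alpha\in S_{\bar c}$, and $\bar c$ lies in $N_\alpha$ and has the label of $\bar a$, require $f_\alpha(\bar a)=\bar c$. Extend $f_\alpha$ to an isomorphism from $B$ onto some $B_\alpha\ge N_\alpha$. Then choose a countable $N_{\alpha+1}\gg B_\alpha$.

The union $N$ is correct. By (5) there is an isomorphism $g:N\to M$. For club many $\delta$ we have $g[N_\delta]=M_\delta$, and then $f=g\circ f_\delta$ proves (a).

For (b), put $\bar c=g^{-1}(\bar m)$. Every sufficiently large $\delta\in S_{\bar c}$ in this club works. ∎

The next two lemmas adapt Shelah's proof of (S2).

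**Lemma 6.** There are countable structures $C$ and $C_0\ge C_1\ge\cdots$ such that $C=\bigcap_nC_n$ and $C\ll C_n$ for every $n$.

*Proof.* Add to $M$ a sort $I=\omega_1$, with its order, and the function $\rho(x)=\min\{\alpha:x\in M_\alpha\}$. A sentence of $L_{\omega_1,\omega}$ true in this structure says that:

- $I$ is a linear order with a least element;
- each $N_i=\{x:\rho(x)\le i\}$ belongs to $\mathcal K$;
- $N_i\ll N_j$ whenever $i<j$.

By Fact 2, this sentence has a countable model with a descending sequence $i_0>i_1>\cdots$. Let $J$ be the nonempty set of points below all the $i_n$. Put $C_n=N_{i_n}$ and $C=\bigcup_{j\in J}N_j$. Then $C=\bigcap_nC_n$, and $C\le C_{n+1}\ll C_n$. ∎

**Lemma 7.** For each large type $q$ there is a continuous $\le$-chain $(E_\alpha)_{\alpha<\omega_1}$ of countable structures with the following properties. Its union $E$ satisfies $M\le E$, and there are $\bar m$ in $M$ and $b\in E\setminus M$ such that $\bar mb$ has label $q$.

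*Proof.* Let $A\le B$ be countable and let $b\in B\setminus A$. We claim that there are countable $A'\le B'$ with $A\ll A'$, $B\le B'$ and $b\notin A'$.

Apply Lemma 5(a), with the same $\delta$, to $(B,A)$ and to the pair $(C_0,C)$ of Lemma 6. After renaming, $A=M_\delta=C$ and $B,C_0\le M$. Take $A'=C_n$ with $b\notin C_n$, and take $B'=M_\gamma$ for a large $\gamma$. This proves the claim.

Now start with countable $A_0\ll E_0$, an instance $(q,\bar m)$ over $A_0$, and a point $b\in q(\bar m,E_0)\setminus A_0$. Iterate the claim, taking unions at limits. This gives continuous chains with $A_\alpha\le E_\alpha$, $A_\alpha\ll A_{\alpha+1}$ and $b\notin A_\alpha$.

The union of the $A_\alpha$ is correct, has size $\aleph_1$, and is a strong submodel of $E$. By (5) we may identify it with $M$. ∎

Lemma 7 gives no control over $\bar m$. We regain control by exchanging the two directions of the construction. The exchange is modelled on Shelah's proof of the weak extension property (see [Va, Lemma 3.5]). Here we also keep track of a parameter and obtain disjointness.

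**Lemma 8.** Let $A\le B$ be countable, and let $(q,\bar a)$ be any large instance over $A$. There are countable $A'\le B'$ such that
$$A\le A',\qquad B\le B',\qquad A'\cap B=A,\qquad q(\bar a,A')\ne q(\bar a,A).$$

*Proof.* Take $(E_\alpha)$, $E$, $\bar m$ and $b$ from Lemma 7. For club many $\delta$ we have
$$E_\delta\cap M=M_\delta\quad\text{and}\quad b\in E_\delta.$$
The tuples $\bar a$ and $\bar m$ have the same label. By Lemma 5(b), after renaming we may assume that $A=M_\delta$ for one such $\delta$, that $B\le M$, and that $\bar a=\bar m$.

Put $A'=E_\delta$. Put $B'=E_\gamma$, where $\gamma\ge\delta$ and $B\subseteq E_\gamma$. All of $A,B,A',B'$ are strong submodels of $E$, so by coherence the inclusions among them are strong. Moreover,
$$A\subseteq A'\cap B\subseteq E_\delta\cap M=A.$$
Finally, $b\in q(\bar a,A')\setminus A$. ∎

### Completion of the proof

We build continuous $\le$-chains of countable structures $A_\alpha\le B_\alpha$, for $\alpha<\omega_1$. At stage $\alpha$, apply Lemma 8 to $A_\alpha\le B_\alpha$ and a large instance over $A_\alpha$, obtaining $A'\le B'$. Put $A_{\alpha+1}=A'$ and choose a countable $B_{\alpha+1}\gg B'$. By the usual bookkeeping, arrange that each large instance over each $A_\beta$ is treated at uncountably many stages.

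Let $A=\bigcup_\alpha A_\alpha$ and $B=\bigcup_\alpha B_\alpha$. Both are correct of size $\aleph_1$, and $A\le B$. Since $A_{\beta+1}\cap B_\beta=A_\beta$ for all $\beta$, induction gives
$$A\cap B_\alpha=A_\alpha\qquad(\alpha<\omega_1).$$

Every large instance over $A$ is an instance over some $A_\alpha$. By the choice of $B_{\alpha+1}$, it has a realization in $B_{\alpha+1}\setminus A_{\alpha+1}$. This realization lies outside $A$. Hence $A\ll B$.

By (5), every correct structure of size $\aleph_1$ therefore has a correct $\ll$-extension of size $\aleph_1$. Build a continuous chain $(N_\alpha)_{\alpha<\omega_2}$ of such structures, with $N_0=M$ and $N_\alpha\ll N_{\alpha+1}$. Correctness persists at limits, because small instances never gain elements.

In the union $N$, small instances define countable sets and large instances define sets of size $\aleph_2$. In particular $N$ is correct, so it is an $L_{\omega_1,\omega}(Q)$-elementary extension of $M$.

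Every subset of $N$ definable from $\bar a$ is a countable union of sets $q(\bar a,N)$. It is therefore countable or of size $\aleph_2$. By induction on formulas, the two readings of $Q$ agree in $N$. ∎
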